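# Vanishing theorems up to bounded torsion in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a regular scheme of mixed characteristic $(0,p)$ and relative dimension $n$ with tame special fibre, we prove that Kawamata–Viehweg vanishing holds up to multiplication by $p^{3n}$. Klt singularities with a tame log resolution are splinters and Cohen–Macaulay up to a similar factor. Without tameness, vanishing holds up to multiplication by $p$ (by $4$ if $p=2$) on regular threefolds, whereas from dimension four on the torsion in Grauert–Riemenschneider vanishing is unbounded.

## 1. Introduction

In characteristic zero, the good behaviour of klt singularities comes from vanishing theorems. In residue characteristic $p$ these theorems fail, and one wants to know by how much.

One approach is to take $p$ large. Kawakami, Takamatsu, Tanaka, Witaszek, Yobuko and Yoshikawa [KTT+24] proved that $\mathbb Q$-factorial klt threefold singularities are quasi-$F$-split for $p>41$. In dimension four this fails for every $p$ [TY26]. Vanishing holds on threefolds of Fano type for $p\gg0$ [Jia26], and Totaro [Tot19] asked what happens in higher dimension. We do not settle that question.

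In mixed characteristic there is a second measure, which makes sense for every prime: the power of $p$ that kills the failure. The following is known.

1. Kodaira vanishing holds on smooth projective $W(k)$-schemes of relative dimension less than $p$ [DI87]. On an arbitrary projective scheme it holds up to finite covers [Bha20].
2. For a fixed singularity, the multiplier ideal and the test ideal defined by finite covers agree after inverting $p$ [BMP+24].

There are also exact results for klt threefolds with $p>5$ [BK23] and for certain lifts of complete intersections [Yos25, Yos26]. As far as we know, no exponent independent of the scheme was available at primes of bad reduction. The purpose of this article is to give one, and to determine the dimensions in which it requires a hypothesis.

Let $k$ be algebraically closed of characteristic $p>0$ and set $W:=W(k)$. Let $Y$ be regular, flat and of finite type over $W$, and let $D$ be a $\mathbb Q$-divisor on $Y$. We call $(Y,D)$ *tame* if $\operatorname{Supp}D\cup Y_k$ is simple normal crossing and the multiplicities of $Y_k$ are prime to $p$. For example, strictly semistable schemes over tamely ramified extensions of $W$ are tame. Set
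$$c(n):=n+1+\Big\lfloor \frac n{p-1}\Big\rfloor+v_p(n!).$$
Then $c(n)\le 3n+1$, and $c(n)=n+1$ for $p\ge n+2$.

**Theorem A** (Theorem 5.1). *Let $f\colon Y\to X$ be a projective morphism of $W$-schemes of finite type, with $Y$ of relative dimension $n$ over $W$. Let $A$ be an $f$-ample $\mathbb Q$-divisor such that $(Y,\{A\})$ is tame. Then*
$$p^{3n}\cdot R^if_*\mathcal O_Y(K_Y+\lceil A\rceil)=0\qquad\text{for all } i>0.$$
*If $p>n$, then $p^n$ suffices.*

**Theorem B** (Theorem 5.2). *Let $(X=\operatorname{Spec}R,\Delta)$ be a log pair of relative dimension $n$ over $W$ with a tame log resolution. Then*
$$p^{c(n)}\mathcal J(X,\Delta)\subseteq\tau_+(X,\Delta).$$
*If $(X,\Delta)$ is klt, then multiplication by $p^{c(n)}$ on $R$ factors through every finite extension of $R$. It also kills $H^j_{\mathfrak m}(R)$ for all $j\le n$ and all maximal ideals $\mathfrak m\ni p$.*

A nontrivial factor is needed here for arbitrarily large $p$ (Remark 5.3). For threefolds, the vanishing theorem needs no assumption on the special fibre or on the base.

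**Theorem C** (Theorem 6.1). *Let $Y$ be a regular integral scheme of dimension three, projective and surjective over a complete Noetherian local domain of mixed characteristic $(0,p)$. Let $A$ be a big and semiample $\mathbb Q$-divisor whose fractional part is simple normal crossing. Then, for $i>0$, the module $H^i(Y,K_Y+\lceil A\rceil)$ is killed by $p$ if $p$ is odd, and by $4$ if $p=2$.*

In particular, Grauert–Riemenschneider vanishing holds up to this factor for every projective resolution of a threefold singularity of mixed characteristic. The dimension is optimal.

**Theorem D** (Theorem 7.1). *Fix $p$, $r\ge1$ and $d\ge3$. There is a $d$-dimensional normal local domain $R$, essentially of finite type over $W$, with the following properties. Let $f\colon Y\to\operatorname{Spec}R$ be any projective birational morphism from a Cohen–Macaulay integral scheme.*

1. *If $d\ge4$, then $p^{r-1}R^{d-3}f_*\omega_Y\ne0$.*
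2. *If $d=3$, then $p^{r-1}f_*\omega_Y\not\subseteq\operatorname{Tr}(\omega_S)$ for some finite extension $R\subseteq S$.*

### 1.1. Overview of the proofs

**1.1.1. Theorems A and B.** Both follow from Theorem 4.1, which says that $p^{c(n)}s$ is a trace from every alteration $Y'$, for each section $s$ of $K_Y+\lceil A\rceil$. As in [EV92], we view $s$ as a top form on a cyclic cover $Z$. Then:

1. A bounded multiple of this form is the Hodge–Tate image of a class in the étale cohomology of the geometric generic fibre of $Z$.
2. By Artin vanishing, this class is a trace from $Z\times_YY'$ with integral coefficients.
3. The Hodge–Tate image of an integral class is an integral form. It gives the required section on $Y'$.

The idea of controlling all alterations through the topology of the generic fibre comes from [Bha20] and [BMP+24], where it is implemented by the $p$-adic Riemann–Hilbert functor. For (1) we use the map from the cotangent complex constructed in [BMS18], together with the antisymmetrisation of [DI87].

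The main difficulty is that $Z$ has bad reduction and that nothing is known about it at infinity. We pass to the Nash blow-up, where the cotangent complex has a locally free quotient. The obstruction to splitting this quotient does not grow when we form $Z$, and tameness implies that it is killed by $p$ over $Y$.

The passage from traces to vanishing follows the hyperplane argument of Huneke and Smith [HS97], with Bhatt's theorem in place of Frobenius.

**1.1.2. Theorems C and D.** Both rest on Galois cohomology of valuation rings. In degree one this cohomology has bounded exponent, by a theorem of Ax. In degree two it does not, and wild quotient singularities detect this. The relation between group cohomology and the depth of invariant rings is classical; see [Fog81] and [Tot24].

## 2. Preliminaries

### 2.1. Notation

1. We set $K:=\operatorname{Frac}W$. The field $C$ is the completion of $\overline K$, and $v$ is its valuation with $v(p)=1$.
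2. An *alteration* is a proper, surjective, generically finite morphism from a normal integral scheme.
3. Let $Y$ be normal, integral, flat and of finite type over $W$, of relative dimension $n$. We regard $\omega_Y=\mathcal O_Y(K_Y)$, the dualising sheaf relative to $W$, as a sheaf of rational $n$-forms. For an alteration $g\colon Y'\to Y$ and a $\mathbb Q$-Cartier $\mathbb Q$-divisor $A$, the trace of forms gives
$$\operatorname{Tr}\colon H^0(Y',K_{Y'}+\lceil g^*A\rceil)\to H^0(Y,K_Y+\lceil A\rceil).$$
4. A *log pair* $(X,\Delta)$ consists of such a scheme $X$ and a $\mathbb Q$-divisor $\Delta\ge0$ with $K_X+\Delta$ $\mathbb Q$-Cartier. A *tame log resolution* is a projective birational morphism $f\colon Y\to X$ with a tame pair $(Y,D)$ such that $D$ contains $\operatorname{Exc}(f)\cup f_*^{-1}\Delta$ and supports an effective divisor $F$ with $-F$ ample over $X$.
5. For affine $X$ we set $\mathcal J(X,\Delta):=H^0(Y,K_Y+\lceil-f^*(K_X+\Delta)\rceil)$ and
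$$\tau_+(X,\Delta):=\bigcap_\pi\operatorname{Tr}H^0\big(X',K_{X'}+\lceil-\pi^*(K_X+\Delta)\rceil\big),$$
where $\pi\colon X'\to X$ runs over all finite alterations.
6. An element of a finite free $W$-module $\Lambda$ is *general* if its images in $\Lambda\otimes k$ and $\Lambda\otimes K$ avoid given proper closed subsets. Such elements exist, because every coset of $p\Lambda$ is Zariski dense in $\Lambda\otimes K$.

### 2.2. Covers of tame pairs

Let $(Y,D)$ be tame with $Y\subseteq\mathbb P^N_W$ locally closed, and let $H$ be a general hyperplane section. Then $(Y,D+H)$ and $(H,D|_H)$ are tame. This is Bertini's theorem, applied to the strata of $\operatorname{Supp}D\cup Y_k$ in each of the two fibres.

The next lemma combines the covering constructions of Kawamata and Bloch–Gieseker.

**Lemma 2.1.** *Let $Y$ be integral of relative dimension $n$, and projective over an affine $W$-scheme $X$ of finite type. Let $A$ be ample with $(Y,\{A\})$ tame. After slightly decreasing the non-integral coefficients of $A$, there is a finite alteration $\pi\colon Y_1\to Y$ of degree prime to $p$ such that:*

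1. *$Y_1$ is tame and $\pi^*A$ is Cartier.*
2. *Pullback of forms maps $\mathcal O_Y(K_Y+\lceil A\rceil)$ into $\pi_*\mathcal O_{Y_1}(K_{Y_1}+\pi^*A)$. Hence it is split by $\operatorname{Tr}/\deg\pi$.*
3. *We have $Y_1=\overline Y_1\setminus T$, where $\overline Y_1$ is integral and projective over $W$ and $T$ is a globally generated effective Cartier divisor. The line bundle $\mathcal O_{Y_1}(\pi^*A)$ extends to an ample line bundle on $\overline Y_1$.*

*Proof.* We may arrange that $mA$ is integral for some $m$ prime to $p$, keeping $A$ ample and $\lceil A\rceil$ unchanged. Let $D_i$ be the components of $\{A\}$. Choose a divisor $M$ with every $mM-D_i$ very ample, and general members $H_{i0},\dots,H_{in}\in|mM-D_i|$. For fixed $i$ these have no common point.

Take the fibre product of the cyclic covers of degree $m$ branched along the $D_i+H_{ij}$, normalise, and choose a component. Étale locally, this adjoins $m$-th roots of the equations of those $D_i$ and $H_{ij}$ that pass through the given point. The result is therefore tame. It is Galois of degree prime to $p$, and the pullback of $A$ is integral. The ramification formula gives (2), because the coefficients of $\lceil A\rceil-A$ are at most $1-1/m$.

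It remains to arrange (3) when $L:=\mathcal O_Y(A)$ is a line bundle. Choose $m$ prime to $p$ such that $L^m$ embeds $Y$ in $\mathbb P^N_W$, and choose a closed immersion $X\subseteq\mathbb A^a_W$. Let $\overline Y$ be the closure of $Y$ in $\mathbb P^N\times\mathbb P^a$, and let $T$ be the pullback of the hyperplane at infinity. Then $Y=\overline Y\setminus T$ and $\mathcal O(1,1)|_Y=L^m$.

General sections $b_0,\dots,b_n$ of $\mathcal O(1,1)$ define a finite morphism $\overline Y\to\mathbb P^n$. Adjoin sections $z_j$ of $L$ with $z_j^m=b_j$, and let $Y_1$ be a component of the result. It is tame, and Galois over $Y$ of degree prime to $p$. Let $\overline Y_1$ be the normalisation of $\overline Y$ in $K(Y_1)$. The ratios $z_i/z_j$ are regular where $b_j\ne0$, so $(z_0:\dots:z_n)$ is a finite morphism $\overline Y_1\to\mathbb P^n$. The pullback of $\mathcal O(1)$ is the required extension. ∎

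### 2.3. Duality and vanishing up to finite covers

Let $(R,\mathfrak m)$ be an excellent local domain of residue characteristic $p$ with a dualising complex. Let $Y$ be integral of dimension $d$ and projective over $R$. Write
$$\mathbb H^j_{\mathfrak m}(Y,\mathcal F):=H^j\big(R\Gamma_{\mathfrak m}R\Gamma(Y,\mathcal F)\big).$$
For a line bundle $L$, the Matlis dual of $\mathbb H^d_{\mathfrak m}(Y,L^{-1})$ is the completion of $H^0(Y,\omega_Y\otimes L)$, and pullback is dual to trace. If $Y$ is Cohen–Macaulay, then $\mathbb H^{d-i}_{\mathfrak m}(Y,L^{-1})$ is dual to $H^i(Y,\omega_Y\otimes L)$ for all $i$; see [BMP+23, §2].

**Theorem 2.2** ([Bha20], [BMP+23, §3]). *Let $Y^+$ be the absolute integral closure of $Y$. If $L$ is big and semiample, then $\mathbb H^j_{\mathfrak m}(Y^+,L^{-1})=0$ for $j<d$. In particular, $H^j_{\mathfrak m}(R^+)=0$ for $j<\dim R$.*

### 2.4. The Hodge–Tate map

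Let $V$ be a smooth rigid space of pure dimension $n$ over $C$, and let $\nu\colon V_{\text{proét}}\to V_{\text{ét}}$ be the projection. We use four results.

**(H1)** [Sch13b, Proposition 3.23, Lemma 3.24]. There is a functorial isomorphism of graded algebras $\bigoplus R^i\nu_*\widehat{\mathcal O}(i)\simeq\bigoplus\Omega^i_V$. It sends the Kummer class of a unit $t$ to $d\log t$.

**(H2)** [Sch13a, Theorem 5.1]. If $V$ is proper, the cokernel of $H^n(V,\mathbb Z_p)\otimes\mathcal O_C\to H^n(V_{\text{proét}},\widehat{\mathcal O}^+)$ is killed by the maximal ideal of $\mathcal O_C$.

**(H3)** [Sch13a, Lemmas 5.5, 5.6]. Let $V$ be the generic fibre of an affine formal scheme $\operatorname{Spf}B$ that is étale over a formal torus over $\mathcal O_C$, with coordinates $t_i$. Then $H^n(V_{\text{proét}},\widehat{\mathcal O}^+(n))$ maps into $B\cdot d\log t_1\wedge\dots\wedge d\log t_n$. The cited lemmas give this up to almost zero modules. That suffices, since $B$ consists of all power-bounded elements of $B[1/p]$.

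**(H4)** [BMS18, §8.2]. The $p$-completion of $\mathbb L_{\widehat{\mathcal O}^+/W}$ is $\widehat{\mathcal O}^+\{1\}[1]$, where $\widehat{\mathcal O}^+\{1\}=(\zeta_p-1)^{-1}\widehat{\mathcal O}^+(1)$. For a unit $t$ of $\mathcal O^+$, the class in $H^1(\widehat{\mathcal O}^+\{1\})$ defined by $d\log t$ is the Kummer class of $t$, up to a universal sign.

For a smooth $C$-scheme $Z$ of pure dimension $n$, (H1) gives the Hodge–Tate map
$$\operatorname{HT}\colon \mathrm H(Z):=H^n_{\text{ét}}(Z,\mathbb Z_p(n))\otimes\mathcal O_C\longrightarrow H^0(Z^{\rm an},\Omega^n).$$
It commutes with pullbacks. It also commutes with traces along proper generically finite surjections of smooth varieties. Indeed, an equality of forms can be checked on the dense open set over which the morphism is finite étale, and there both traces are locally sums over the sheets.

## 3. Étale classes and top forms

In this section we prove the two cohomological statements used in Theorem 4.1. The first produces étale classes and requires nothing of the special fibre.

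**Proposition 3.1.** *Let $Z$ be flat and projective over $W$, with smooth generic fibre of pure dimension $n$. Let $\mathcal V$ be a vector bundle of rank $n$, and let $u\colon\mathcal V\to\mathbb L_{Z/W}$ be a morphism in the derived category. Let $\omega$ be a form in the image of the induced map $H^0(Z,\det\mathcal V)\to H^0(Z_K,\Omega^n)$. Then*
$$a\omega\in\operatorname{HT}(\mathrm H(Z_C))\qquad\text{whenever } v(a)>\frac n{p-1}+v_p(n!).$$

*Proof.* Set $V:=Z_C^{\rm an}$. Since $Z$ is proper, specialisation gives a morphism of ringed sites $\lambda\colon(V_{\text{proét}},\widehat{\mathcal O}^+)\to(Z,\mathcal O_Z)$. By (H4) we obtain
$$e\colon\lambda^*\mathcal V\to L\lambda^*\mathbb L_{Z/W}\to\widehat{\mathcal O}^+\{1\}[1].$$
Near the special fibre, $\Omega^1_{Z/W}$ is generated by logarithmic differentials of units. By (H1) and (H4), a local section $x$ of $\mathcal V$ therefore gives a class $e(x)$ whose associated one-form is $\pm u(x)$.

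Let $\sigma\in H^0(Z,\det\mathcal V)$ map to $\omega$. Apply the antisymmetrisation $\det\mathcal V\to\mathcal V^{\otimes n}$ and then $e^{\otimes n}$. This gives a class in $H^n(V_{\text{proét}},\widehat{\mathcal O}^+\{n\})$. Where $\sigma=x_1\wedge\dots\wedge x_n$, it equals $\pm n!\,e(x_1)\cup\dots\cup e(x_n)$. Its associated form is thus $\pm n!\,\omega$.

Hence $(\zeta_p-1)^nn!\,\omega$ comes from $H^n(V_{\text{proét}},\widehat{\mathcal O}^+(n))$. Now apply (H2) and the comparison of algebraic and analytic étale cohomology. ∎

The second statement lifts étale classes to alterations without any loss.

**Lemma 3.2.** *Let $g\colon U'\to U$ be a proper generically finite surjection of smooth $C$-schemes of pure dimension $n$. If $U$ is affine, then $\operatorname{Tr}\colon\mathrm H(U')\to\mathrm H(U)$ is surjective.*

*Proof.* Cohomology with coefficients in $\Lambda=\mathbb Z/p^r$ is finite, so it suffices to treat these coefficients. Let $j\colon U_0\to U$ be a dense open subset over which $g$ is finite étale. Let $j'\colon U_0'\to U'$ be its preimage, and let $g_0\colon U'_0\to U_0$ be the restriction. Consider
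$$H^n(U',j'_!\Lambda)=H^n(U,j_!g_{0*}\Lambda)\to H^n(U,j_!\Lambda)\to H^n(U,\Lambda).$$
The first arrow comes from a surjection of constructible sheaves. It is surjective because $H^{n+1}(U,-)=0$ by Artin vanishing. The second is surjective because $U\setminus U_0$ is affine of dimension less than $n$.

The composite factors through the trace $H^n(U',\Lambda)\to H^n(U,\Lambda)$, since a morphism $j_!g_{0*}\Lambda\to\Lambda$ is determined by its restriction to $U_0$. ∎

## 4. A uniform bound for traces

The purpose of this section is to prove the following theorem.

**Theorem 4.1.** *Let $Y$ be integral of relative dimension $n$ over $W$, and projective over an affine $W$-scheme of finite type. Let $A$ be an ample $\mathbb Q$-divisor with $(Y,\{A\})$ tame. Then, for every alteration $g\colon Y'\to Y$,*
$$p^{c(n)}H^0(Y,K_Y+\lceil A\rceil)\subseteq\operatorname{Tr}H^0(Y',K_{Y'}+\lceil g^*A\rceil).$$

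*Proof.* We are free to replace $Y'$ by an alteration dominating it, and to decrease $A$ while fixing $\lceil A\rceil$. By Lemma 2.1 and resolution in characteristic zero, we may assume the following.

- $L:=\mathcal O_Y(A)$ is a line bundle.
- $Y=\overline Y\setminus T$ as in Lemma 2.1(3), and $L$ extends to an ample line bundle $\overline L$ on $\overline Y$.
- $g$ is projective and $Y'_K$ is smooth.

If $n=0$, then $g$ is finite flat and $Y$ is affine, so the trace is surjective. Assume $n\ge1$ and fix $s\in H^0(Y,\omega_Y\otimes L)$. We omit pullbacks of line bundles from the notation.

Let $\mu\colon\widehat Y\to\overline Y$ be the Nash blow-up. Thus $\widehat Y$ is integral, $\mu$ is projective and an isomorphism over $Y_K$, and $Q:=\mu^*\Omega^1_{\overline Y/W}/\text{torsion}$ is locally free of rank $n$. Define $\mathcal K$ by the triangle
$$\mathcal K\to L\mu^*\mathbb L_{\overline Y/W}\to Q.$$

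**Step 1.** *Over $Y$, the complex $\mathcal K$ is a sheaf killed by $p$, and $p\,\mu^*\omega_Y\subseteq\det Q$.*

This is clear on the generic fibre. Let $y\in Y_k$ be a closed point. Choose regular parameters $x_1,\dots,x_{n+1}$ with $p=wx_1^{m_1}\cdots x_r^{m_r}$, where $w$ is a unit and $p\nmid m_1$.

The scheme $Y$ is a generically smooth local complete intersection over $W$. So $\mathbb L_{Y/W}=\Omega^1_{Y/W}$ has projective dimension at most one. At $y$ it is generated by the $dx_i$, and hence is the quotient of $\mathcal O^{n+1}$ by a single relation $\theta=(\theta_1,\dots,\theta_{n+1})$.

Write $dw=\sum w_i\,dx_i$. The relation $dp=0$ is a multiple of $\theta$, and its first coordinate is
$$(m_1w+x_1w_1)\,x_1^{m_1-1}x_2^{m_2}\cdots x_r^{m_r}.$$
The first factor is a unit, so $p\in(\theta_1)$.

Locally on $\widehat Y$, the kernel of $\mathcal O^{n+1}\to Q$ is generated by a unimodular vector $\theta'$, and $\theta=j\theta'$ for a function $j$. Then $\mathcal K\simeq\mathcal O/(j)$ and $\det Q=j\,\mu^*\omega_Y$. Since $j$ divides $p$, Step 1 follows.

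**Step 2.** *Construction of a cyclic cover.*

Set $\mathcal K':=\tau_{\ge-n-1}\mathcal K$, a bounded complex with coherent cohomology. Its endomorphisms over $\mu^{-1}(Y)$ form the group $\varinjlim_N\operatorname{Hom}(\mathcal K',\mathcal K'(NT))$. By Step 1 there is an $N\ge0$ such that
$$\mathcal K'\to\mathcal K'(G)\ \text{ is zero},\qquad\text{where } G:=\operatorname{div}(p)+N\mu^*T.\tag{4.1}$$
The integer $N$ does not depend on $\overline L$.

By Step 1, $ps$ extends to a section of $\det Q\otimes\overline L(eT)$ for some $e\ge0$. Replace $\overline L$ by the ample line bundle $\overline L((e+nN)T)$. Then
$$p^{n+1}s\in H^0\big(\widehat Y,\det(Q(-G))\otimes\overline L\big).\tag{4.2}$$

Choose $m\ge2$ prime to $p$ with $\overline L^m$ very ample. A general $b\in H^0(\overline Y,\overline L^m)$ has the following properties.

(a) At each point of $\widehat Y$ where $b$ vanishes, $db$ is nonzero in the fibre of $Q\otimes\overline L^m$.

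(b) The zero divisors of $b$ on $Y_K$ and $Y'_K$ are smooth and nonempty.

(c) The section $b$ vanishes on no component of $Y'_k$.

For (a), failure at a given closed point imposes $n+1$ independent linear conditions on $b$ modulo $p$, whereas $\dim\widehat Y_k=n$. So (a) holds on $\widehat Y_k$, and then on $\widehat Y$ by properness. Property (b) is Bertini's theorem in characteristic zero, and (c) is clear.

Let $\overline Z\to\overline Y$ be the cover $z^m=b$, where $z$ is a section of $\overline L$. Denote its base changes to $\widehat Y$, $Y$ and $Y'$ by $\widehat Z$, $Z$ and $Z'$. These schemes are integral, and $Z_K$ and $Z'_K$ are smooth. The quotient $s/z$ is a regular $n$-form on $Z_K$. The covering group acts on it through a faithful character $\chi$.

Set $h:=\lfloor n/(p-1)\rfloor+v_p(n!)$, and fix $a\in\overline K$ with
$$\frac n{p-1}+v_p(n!)<v(a)<h+1.$$

**Step 3.** *There is a class $\gamma\in\mathrm H(Z_C)_\chi$ with $\operatorname{HT}(\gamma)=ap^{n+1}s/z$.*

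On $\widehat Z$, with all pullbacks derived, define $Q_Z$ by the triangle
$$\mathcal K|_{\widehat Z}\to\mathbb L_{\overline Z/W}|_{\widehat Z}\to Q_Z.\tag{4.3}$$
Locally $\overline Z$ is the hypersurface $z^m=b$ in $\overline Y\times\mathbb A^1$. Hence $Q_Z$ is locally the cone of
$$\mathcal O\to Q\oplus\mathcal O\,dz,\qquad1\mapsto(-db,\ mz^{m-1}dz).$$
This map vanishes nowhere, by (a) and because $p\nmid m$. So $Q_Z$ is a vector bundle of rank $n$, and $\det Q_Z=\det Q\otimes\mathcal O((m-1)\operatorname{div}z)$. By (4.2),
$$p^{n+1}s/z\in H^0\big(\widehat Z,\det(Q_Z(-G))\big).$$

The class of (4.3) lies in $H^1(\widehat Z,Q_Z^\vee\otimes\mathcal K)$. This group is unchanged when $\mathcal K$ is replaced by $\mathcal K'$, since $\widehat Z$ is flat over $\widehat Y$ and has dimension $n+1$. By (4.1), the inclusion $Q_Z(-G)\to Q_Z$ therefore lifts to a morphism
$$Q_Z(-G)\to\mathbb L_{\overline Z/W}|_{\widehat Z}.$$

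Choose a blow-up $\widetilde Z\to\widehat Z$ that has smooth generic fibre and is an isomorphism over $Z_K$. Let $\mathcal V$ be the pullback of $Q_Z(-G)$. We obtain $u\colon\mathcal V\to\mathbb L_{\widetilde Z/W}$, which is the identity of $\Omega^1$ over $Z_K$.

Proposition 3.1 gives a class in $\mathrm H(\widetilde Z_C)$ with Hodge–Tate image $ap^{n+1}s/z$. Restrict it to $Z_C$ and project to the $\chi$-eigenspace. The projection is integral because $p\nmid m$. This proves Step 3.

**Step 4.** *Lifting the class to $Z'$.*

Let $U\subseteq Z_C$ and $U'\subseteq Z'_C$ be the open sets where $z\ne0$. The scheme $U$ is affine, because $T+\operatorname{div}(b)$ is ample on $\overline Y$. The covering group fixes the smooth divisors $\{z=0\}$ pointwise. The Gysin sequences therefore give
$$\mathrm H(Z_C)_\chi=\mathrm H(U)_\chi,\qquad\mathrm H(Z'_C)_\chi=\mathrm H(U')_\chi.$$
By Lemma 3.2, we have $\gamma=\operatorname{Tr}\gamma'$ for some $\gamma'\in\mathrm H(Z'_C)_\chi$.

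The $\chi$-part of the direct image of $\Omega^n_{Z'_C}$ is $z^{-1}(\Omega^n_{Y'_C}\otimes L)$. Thus
$$s':=z\operatorname{HT}(\gamma')\in H^0\big((Y'_C)^{\rm an},\Omega^n\otimes L\big),\qquad\operatorname{Tr}s'=ap^{n+1}s.$$

**Step 5.** *Descent to $W$.*

By the reduced fibre theorem [Stacks, Tag 09IJ], there is a finite extension $E/K$ containing $a$ such that the normalisation $Y''$ of $Y'\otimes\mathcal O_E$ has reduced special fibre. Near the generic points of that fibre, $Y''$ is smooth over $\mathcal O_E$. By (c), the cover $z^m=b$ is étale there and $z$ generates $L$. So (H3) shows that $s'$ is integral on small affine formal neighbourhoods of these points.

The $\mathcal O_E$-module $\mathcal O_C$ is topologically free on a basis containing $1$. Choose an $\mathcal O_E$-linear retraction $\mathcal O_C\to\mathcal O_E$. Sections of a coherent sheaf on an affinoid extend from $E$ to $C$ by completed tensor product, so we may apply the retraction to $s'$. We obtain an analytic section $s''$ over $E$. It is integral on the same neighbourhoods, and its trace is still $ap^{n+1}s$.

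Set $P:=H^0(Y'',\omega_{Y''/\mathcal O_E}\otimes L)$, and write $(-)^\wedge$ for $p$-adic completion. By the theorem on formal functions, $s''$ restricts to an element of $P^\wedge[1/p]$. The sheaf $\omega_{Y''/\mathcal O_E}$ satisfies $S_2$, so its restriction to the special fibre has no embedded points. Integrality at the generic points therefore gives $s''\in P^\wedge$.

The element $a/p^h$ lies in $\mathcal O_E\setminus p\mathcal O_E$, so it belongs to a $W$-basis of $\mathcal O_E$. Hence some $\delta$ in the inverse different satisfies $\operatorname{Tr}_{E/K}(\delta a)=p^h$. Then $\delta s''$ lies in $H^0(Y'',\omega_{Y''/W}\otimes L)^\wedge$. Its trace to $Y$ factors through $Y'$ and equals
$$p^{h+n+1}s=p^{c(n)}s.$$

Let $M$ be the cokernel of the trace from $Y'$. We have shown that $p^{c(n)}s$ vanishes in $M^\wedge$. The module $M$ is finitely generated over the affine base. Moreover $M[1/p]=0$, because $\operatorname{Tr}\circ g^*=\deg g$ on the generic fibre. Thus $M=M^\wedge$, which completes the proof. ∎

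## 5. Vanishing theorems and klt singularities

We are ready to prove Theorems A and B.

**Theorem 5.1.** *In the situation of Theorem A, the sheaf $R^if_*\mathcal O_Y(K_Y+\lceil A\rceil)$ is killed by $p^{c(n-i)}$ for $1\le i\le n$, and is zero for $i>n$.*

This implies Theorem A, since $c(n-i)\le3n$, and $c(n-i)\le n$ when $p>n$.

*Proof.* We may assume that $X$ is affine, that $X$ and $Y$ are integral, and that $f$ is surjective. By Lemma 2.1(2), we may also assume that $L=\mathcal O_Y(A)$ is a line bundle. By vanishing in characteristic zero, the sheaf in question is supported on $X_k$. Fix a closed point $\mathfrak m\in X_k$.

Set $j:=n+1-i$. By duality, we must bound the exponent of $\mathbb H^j_{\mathfrak m}(Y,L^{-1})$. This group is zero for $j\le0$, so let $1\le j\le n$.

If $H$ is a sufficiently ample divisor, then $\mathbb H^j_{\mathfrak m}(Y,L^{-1}(-H))=0$ by duality and Serre vanishing. Cutting repeatedly by general such divisors, we find a tame subscheme $S\subseteq Y$ of relative dimension $j-1$ for which
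$$\mathbb H^j_{\mathfrak m}(Y,L^{-1})\to\mathbb H^j_{\mathfrak m}(S,L^{-1})$$
is injective.

Take a class $\eta$ in the source. By Theorem 2.2, it dies on a finite cover of $Y$. Its restriction to a component $S_0$ of $S$ therefore dies on a finite alteration $S'\to S_0$. The kernel of
$$\mathbb H^j_{\mathfrak m}(S_0,L^{-1})\to\mathbb H^j_{\mathfrak m}(S',L^{-1})$$
is dual to the cokernel of the trace. By Theorem 4.1 it is killed by $p^{c(j-1)}=p^{c(n-i)}$, and hence so is $\eta$. ∎

**Theorem 5.2.** *Theorem B holds.*

*Proof.* Let $f\colon Y\to X$ and $F$ be as in §2.1(4). For $0<\epsilon\ll1$, the divisor $A:=-f^*(K_X+\Delta)-\epsilon F$ is ample. The pair $(Y,\{A\})$ is tame, and $H^0(Y,K_Y+\lceil A\rceil)=\mathcal J(X,\Delta)$.

Let $\pi\colon X'=\operatorname{Spec}R'\to X$ be a finite alteration, and let $g\colon Y'\to Y$ be the normalisation of $Y$ in $K(X')$. Since $Y'\to X'$ is proper and birational,
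$$H^0(Y',K_{Y'}+\lceil g^*A\rceil)\subseteq H^0\big(X',K_{X'}+\lceil-\pi^*(K_X+\Delta)\rceil\big).$$
Theorem 4.1 now gives $p^{c(n)}\mathcal J(X,\Delta)\subseteq\tau_+(X,\Delta)$.

The right-hand side of the display lies in $\operatorname{Hom}_R(R',R)$, and the trace is evaluation at $1$. If $(X,\Delta)$ is klt, then $\mathcal J(X,\Delta)=R$. So there is an $R$-linear map $R'\to R$ with $1\mapsto p^{c(n)}$. Every finite extension of $R$ maps to such an $R'$. Finally, by Theorem 2.2, each class in $H^j_{\mathfrak m}(R)$ with $j\le n$ dies in some $R'$, and is therefore killed by $p^{c(n)}$. ∎

**Remark 5.3.** The factor cannot be omitted, as the following adaptation of an example in [CTW18] shows. Let $p\equiv2\pmod3$. Choose $e,N\ge p$ with $p\nmid e$ and $3\mid N$, let $\varpi^e=p$, and set
$$R:=W[\varpi][x,y,z]/(x^3+y^3+z^3+\varpi^N).$$
Blowing up the singular point $N/3$ times gives a crepant resolution that is strictly semistable over $W[\varpi]$. Thus $R$ is klt and has a tame log resolution.

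Expanding $x^{2p}=x(x^3)^{(2p-1)/3}$ gives $x^{2p}\equiv\alpha y^p+\beta z^p\pmod{\varpi^N}$ for some $\alpha,\beta\in R$. The $p$-th power of $x^2-\alpha^{1/p}y-\beta^{1/p}z$ then lies in $\varpi^pR^+$, so $x^2\in(y,z,\varpi)R^+$. Since $x^2\notin(y,z,\varpi)R$, the ring $R$ is not a splinter.

## 6. Threefolds with arbitrary reduction

In this section we drop tameness. Set $\epsilon:=1$ for odd $p$ and $\epsilon:=2$ for $p=2$, so that $\epsilon\ge p/(p-1)^2$.

We use Ax's theorem [Ax70, Proposition 1]. Let $(F,w)$ be a henselian valued field of mixed characteristic $(0,p)$, and let $\xi\in\overline F$ satisfy $w(\xi'-\xi)\ge a$ for all conjugates $\xi'$. Then there is $b\in F$ with
$$w(\xi-b)\ge a-\frac p{(p-1)^2}\,w(p).$$

**Theorem 6.1.** *Let $(R,\mathfrak m)$ be a complete Noetherian local domain of mixed characteristic $(0,p)$. Let $Y$ be regular, integral, of dimension $d$, and projective and surjective over $R$. Let $A$ be a big and semiample $\mathbb Q$-divisor whose fractional part is simple normal crossing. Then $p^\epsilon$ kills $H^i(Y,K_Y+\lceil A\rceil)$ for $i\ge\max\{1,d-2\}$.*

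*Proof.* Let $\Gamma$ be the absolute Galois group of $K(Y)$, and let $\pi\colon Y^+\to Y$ be the absolute integral closure. Set
$$\mathcal F:=\pi_*\mathcal O_{Y^+}(-\pi^*A),\qquad\mathcal G:=\mathcal F^\Gamma=\mathcal O_Y(-\lceil A\rceil).$$
Let $\mathcal C$ be the complex of locally constant cochains of $\Gamma$ with values in $\mathcal F$, and set $\mathcal H:=\mathcal H^1(\mathcal C)$. We have a triangle
$$\mathcal G\to\mathcal C\to\tau_{\ge1}\mathcal C.\tag{6.1}$$

Each term of $\mathcal C$ is a filtered colimit of finite sums of copies of $\mathcal F$. Theorem 2.2, applied on a finite cover where $A$ is Cartier, gives $\mathbb H^j_{\mathfrak m}(Y,\mathcal C)=0$ for $j<d$. In this range, (6.1) shows that $\mathbb H^j_{\mathfrak m}(Y,\mathcal G)$ vanishes for $j\le1$ and embeds in $H^0(Y,\mathcal H)$ for $j=2$. By duality, it is enough to prove that $p^\epsilon\mathcal H=0$.

We first show that $\mathcal H$ has no associated point $y$ of codimension at least two. By normality, $H^0_y(\mathcal F)=H^1_y(\mathcal F)=0$. So (6.1) gives
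$$H^0_y(\mathcal H)=\ker\big(H^2_y(\mathcal G)\to H^2_y(\mathcal F)\big).$$
In codimension at least three, $H^2_y(\mathcal G)=0$. In codimension two, adjoin roots of the local equations of $\{A\}$ to obtain a regular local ring $B$ on which $A$ is Cartier. The monomial basis shows that $\mathcal G_y$ is a direct summand of $B(-A)$. Finite normal extensions of $B$ are flat, since $\dim B=2$. Thus $\mathcal G_y\to\mathcal F_y$ is pure and the kernel vanishes.

It remains to consider stalks in codimension at most one. They vanish in residue characteristic zero. Let $y$ have codimension one and residue characteristic $p$. Let $w$ be an extension of its normalised valuation to $\overline{K(Y)}$, and let $a$ be the coefficient of $A$ at $y$. Then
$$\mathcal F_y=\{\xi\mid w(\sigma\xi)\ge a\text{ for all }\sigma\in\Gamma\}.$$

By the additive Hilbert 90, a cocycle with values in $\mathcal F_y$ has the form $\sigma\mapsto\sigma\xi-\xi$ with $\xi\in\overline{K(Y)}$. Apply Ax's theorem over the henselisation, in which $K(Y)$ is dense. We get $b\in K(Y)$ with $w(\xi-b)\ge a-\epsilon w(p)$. The same bound holds for every $\sigma\xi-b$, because $w(\sigma\xi-\xi)\ge a$. Hence $p^\epsilon(\xi-b)\in\mathcal F_y$, and $p^\epsilon$ times the cocycle is a coboundary. ∎

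## 7. Wild singularities with unbounded torsion

Fix $d=n+1\ge3$ and $q=p^r$, and let $G=\langle\sigma\rangle$ be cyclic of order $q$. Artin–Schreier–Witt theory gives a smooth projective curve over $k$ with a faithful action of $G$ and a fixed point. By the Oort conjecture, proved in [OW14] and [Pop14], the curve and the action lift to a smooth projective curve $\mathcal D$ over a discrete valuation ring $V$ finite over $W$.

The fixed scheme of $\sigma$ is a Cartier divisor on $\mathcal D$ with finite special fibre, so it is flat over $V$. After enlarging $V$, we get a fixed section $P$. If $x$ is a local equation of $P$, then $\sigma x\equiv\zeta x\pmod{x^2}$. The root of unity $\zeta$ has exact order $q$, because the generic fibre has characteristic zero.

Let $S$ be the local ring of $\mathcal D^n$ at the closed point of $P^n$, with the diagonal action of $G$. Set $(R,\mathfrak m):=S^G$.

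**Theorem 7.1.** *There is a class $\eta\in H^3_{\mathfrak m}(R)$ that dies in $H^3_{\mathfrak m}(S)$ and has order exactly $q$ in $\mathbb H^3_{\mathfrak m}(Y,\mathcal O_Y)$ for every projective birational $Y\to\operatorname{Spec}R$ with $Y$ integral. Consequently, Theorem D holds.*

*Proof.* **Step 1.** *Construction of $\eta$.*

Set $M:=R\Gamma(G,S)$. For $j>0$, the module $H^j(G,S)$ is killed by $q$. A non-maximal prime of $S$ containing $p$ maps to the generic point of $\mathcal D_k$ under some projection, so its inertia group is trivial. Hence $H^j(G,S)$ is supported at $\mathfrak m$. Also $H^2_{\mathfrak m}(M)=0$, because $S$ has depth at least three.

The triangle $R\to M\to\tau_{\ge1}M$ thus gives an injection $H^2(G,S)\to H^3_{\mathfrak m}(R)$ whose image dies in $H^3_{\mathfrak m}(S)$. Let $\alpha\in H^2(G,S)=S^G/\operatorname{Tr}(S)$ be the class of $1$, and let $\eta$ be its image. Then $q\eta=0$.

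**Step 2.** *A divisor at which $\alpha$ has order $q$.*

Let $\varpi$ be a uniformiser of $V$, with $\varpi^NV=qV$. Starting from $\operatorname{Spec}S$, blow up the closed point of the strict transform of $P^n$ a total of $N$ times. The result $Y'$ is regular, carries an action of $G$, and satisfies $R\Gamma(Y',\mathcal O_{Y'})=S$.

Let $B$ be the local ring of the last exceptional divisor. With $y_i:=x_i/\varpi^N$, we have
$$B/qB=(V/qV)[y_1,\dots,y_n]_{(\varpi)},\qquad\sigma y_i=\zeta y_i.$$
Every element of this ring can be written with an invariant denominator, and every monomial has trace zero. So $\operatorname{Tr}(B)\subseteq qB$, and $\alpha$ has order $q$ in $H^2(G,B)$.

**Step 3.** *The class $\eta$ has order $q$ on $Y$.*

It suffices to prove this on a higher model. We may therefore assume that $Y$ is normal and has a morphism $h\colon Y\to Y'/G$. Let $Y''$ be the normalisation of $Y$ in $\operatorname{Frac}S$, and let $g\colon Y''\to Y'$ be the induced equivariant birational morphism.

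By duality, $R\operatorname{Hom}(Rg_*\mathcal O_{Y''},\mathcal O_{Y'})$ has no cohomology in negative degrees, and its $H^0$ is $H^0(Y'',K_{Y''/Y'})$. Morphisms in the equivariant derived category therefore correspond to invariant sections. Since $Y'$ is regular, $K_{Y''/Y'}\ge0$. The section $1$ gives an equivariant retraction of $\mathcal O_{Y'}\to Rg_*\mathcal O_{Y''}$.

Let $\mathcal M$ be the complex on $Y'/G$ of derived $G$-invariants of $\mathcal O_{Y'}$. Then $R\Gamma(\mathcal M)=M$. The retraction factors the natural map as
$$\mathcal O_{Y'/G}\to Rh_*\mathcal O_Y\to\mathcal M.$$
Let $\mathcal N$ be the cone of the second arrow. We obtain a morphism from the triangle $R\to M\to\tau_{\ge1}M$ to the triangle
$$R\Gamma(Y,\mathcal O_Y)\to M\to R\Gamma(\mathcal N).$$
As $H^2_{\mathfrak m}(M)=0$, the image of $\eta$ in $\mathbb H^3_{\mathfrak m}(Y,\mathcal O_Y)$ has the same order as the image of $\alpha$ in $\mathbb H^2_{\mathfrak m}(\mathcal N)$.

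The morphism $h$ is an isomorphism over the codimension one point with local ring $B^G$. The stalk of $\mathcal H^2(\mathcal N)$ there is $H^2(G,B)$. By Step 2, the order is $q$.

**Step 4.** *Proof of Theorem D.*

Let $Y$ be Cohen–Macaulay; such models exist by [Kaw00]. The group $\mathbb H^3_{\mathfrak m}(Y,\mathcal O_Y)$ is dual to $R^{d-3}f_*\omega_Y$, which proves (1). If $d=3$, then $\eta$ pairs to zero with $\operatorname{Tr}(\omega_S)$ but not with $p^{r-1}f_*\omega_Y$. This proves (2). ∎
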